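\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Sinf}{S^{2}_{\infty}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Minimal Fibrations of Hyperbolic 3-Manifolds Are Nowhere Dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson conjectured that no closed hyperbolic $3$-manifold is fibered by minimal surfaces. We prove that, for every closed hyperbolic $3$-manifold, the conjecture holds for an open and dense set of the fibrations of its finite covers. We also show that every such manifold virtually contains quasi-Fuchsian surfaces with exponentially many stable minimal representatives. No short geodesic is needed for either result.
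\end{abstract}

\maketitle

\section{Introduction}

Let $M=\H^{3}/G$ be a closed oriented hyperbolic $3$-manifold. A subgroup $\Gamma\subset G$ is \emph{quasi-Fuchsian} if it is the fundamental group of a closed oriented surface $S$ and its limit set $\Lambda(\Gamma)\subset\Sinf$ is a Jordan curve. Then $\H^{3}/\Gamma\cong S\times\R$. By the work of Kahn and Markovic \cite{KM} and of Agol \cite{Agol08,Agol13}, $G$ has many such subgroups, and $M$ has many finite covers that fiber over the circle. A fibration is called \emph{minimal} if all of its fibers are minimal surfaces.

A quasi-Fuchsian surface, or a fiber, is isotopic to at least one minimal surface, and the basic question is how many there can be. Uhlenbeck \cite{Uhl} proved uniqueness when the principal curvatures lie in $(-1,1)$. Wang \cite{Wang} showed that a short geodesic with large twisting forces a quasi-Fuchsian manifold to contain two minimal surfaces, and Huang and Wang \cite{HW15} constructed examples with arbitrarily many. At the other extreme, Anderson \cite[p.~289]{And} conjectured that a closed hyperbolic $3$-manifold contains no one-parameter family of closed minimal surfaces. In particular, minimal fibrations should not exist.

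Wolf and Wu \cite{WW} excluded the minimal fibrations whose leaves move by a flow determined by their principal curvatures. Hass \cite{Hass}, in work that originated in conversations with Thurston, and Huang and Wang \cite{HW19} found fibered manifolds with no minimal fibration. Their obstruction is again a very short geodesic. For a general $M$, these results leave open even the possibility that every fibration of every finite cover is isotopic to a minimal one.

We show that the opposite is true generically. For a finite cover $M'$ of $M$ and $\xi\in H^{1}(M';\R)$, put
\begin{equation}\label{eq:norm}
 \|\xi\|=\inf\Big\{\int_{M'}|\theta|\ :\ \theta\text{ is a closed $1$-form in the class }\xi\Big\},
 \qquad |\xi|=\frac{\|\xi\|}{\Vol(M')} .
\end{equation}
The norm $\|\cdot\|$ lies between $\pi$ and $2\pi$ times the Thurston norm \cite{BD}, and $|\cdot|$ is unchanged by pulling back to a further finite cover. So $|\cdot|$ is a norm on the \emph{virtual cohomology}
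\[
 \Vcal(M)=\varinjlim H^{1}(M';\R),
\]
where the limit is over the finite index subgroups of $G$. Call a class \emph{fibered} if it is a positive multiple of the class of a fibration of some finite cover. The fibered classes are dense in $\Vcal(M)$, by Agol's theorems. In Definition \ref{def:minimal} we define \emph{minimal} classes; they include all positive multiples of the classes of minimal fibrations.

\begin{theorem}\label{thm:main}
For every closed hyperbolic $3$-manifold $M$ there is $c>0$ such that each ball of radius $r$ in $\Vcal(M)$ contains a ball of radius $cr$ with no minimal class. In particular, there is an open and dense subset of the set of fibered classes on which no fibration is isotopic to a minimal one.
\end{theorem}

This is a generic form of Anderson's conjecture, valid in every commensurability class. It is analogous to Ma\~n\'e's generic theorems for minimizing measures \cite{Mane}, except that the metric is rigid and we perturb the class by passing to covers. It does not settle the full conjecture, since a nowhere dense set of exceptions is not excluded.

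The same construction shows that the non-uniqueness found in \cite{Wang,HW15} occurs in every commensurability class as well.

\begin{theorem}\label{thm:many}
For every closed hyperbolic $3$-manifold $M$ there is $C>0$ with the following property. For each $n\geq1$, some finite cover of $M$ contains an embedded quasi-Fuchsian surface of genus at most $Cn$ that is isotopic to at least $2^{n}$ distinct embedded stable minimal surfaces.
\end{theorem}

Both results start from the fact that the limit set of a surface subgroup of $G$ can have any rough shape.

\begin{theorem}\label{thm:shape}
Any two disjoint continua in $\Sinf$ are separated by the limit set of a quasi-Fuchsian subgroup of $G$.
\end{theorem}

We choose the shape so that an area minimizing surface is forced to have a compressible handle. Such a surface cannot be close to a leaf of a minimal foliation. We then lift it to covers with uniformly positive Cheeger constants, where a small multiple of its class can be added to any given class with almost no cancellation of area.

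Section \ref{sec:limit} proves Theorem \ref{thm:shape}. Section \ref{sec:linked} describes the shape and proves Theorem \ref{thm:many}. Section \ref{sec:norm} studies the norm \eqref{eq:norm}, section \ref{sec:fol} studies minimal foliations, and section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.

\section{Limit sets of surface subgroups}\label{sec:limit}

We write $\Omega(\Gamma)=\Sinf\setminus\Lambda(\Gamma)$. For standard facts about Kleinian groups we refer to \cite{MT}. The following two theorems will be used.

\begin{theorem}[\cite{KM}; see also \cite{BW}]\label{thm:KM}
Any two distinct points of $\Sinf$ are separated by the limit set of a quasi-Fuchsian subgroup of $G$.
\end{theorem}

\begin{theorem}[\cite{Agol08,Agol13,HaW}]\label{thm:Agol}
After $M$ is replaced by a finite cover, the following hold.
\begin{enumerate}
\item Every convex cocompact subgroup $\Gamma\subset G$ is an intersection of finite index subgroups. Hence, by \cite{Scott}, each compact subset of $\H^{3}/\Gamma$ embeds in an intermediate finite cover of $M$.
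\item Every convex cocompact subgroup of $G$ is a retract of a finite index subgroup.
\item Every nonzero rational class on a finite cover of $M$ pulls back, in a further finite cover, to a limit of fibered classes.
\end{enumerate}
\end{theorem}

Our theorems are unaffected by passing to a finite cover, so we assume (1)--(3) from now on. The next lemma is a form of the combination theorems of Gitik \cite{Gitik}, Baker and Cooper \cite{BC} and Mart\'inez-Pedroza \cite{MP}. We include the proof because we need to locate the limit set.

\begin{lemma}\label{lem:combine}
Let $A,B\subset G$ be convex cocompact, and let $U$ be a neighborhood of $\Lambda(A)\cup\Lambda(B)$. There are finite index subgroups $A'\subset A$ and $B'\subset B$ that generate a convex cocompact group with limit set in $U$.
\end{lemma}

\begin{proof}
Fix $o\in\H^{3}$, and write $|g|=\dist(o,go)$ and $E=A\cap B$. Choose $r$ such that each segment $[o,go]$ with $g\in A$ lies within distance $r$ of $Ao$, and likewise for $B$.

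There is $r'$ such that a point within distance $r+1$ of both $Ao$ and $Bo$ is within distance $r'$ of $Eo$. Indeed, if $\dist(ao,bo)\leq2r+2$ with $a\in A$ and $b\in B$, then $f=a^{-1}b$ lies in a finite set. Fix one expression $f=a_{f}^{-1}b_{f}$ of this kind for each $f$ that occurs. Then $aa_{f}^{-1}=bb_{f}^{-1}$ belongs to $E$.

Let $L$ be large. By Theorem \ref{thm:Agol}(1), there is a finite index subgroup $G'\supset E$ containing no element $g\notin E$ with $|g|\leq L$. Put $A'=A\cap G'$, $B'=B\cap G'$ and $\Gamma=\langle A',B'\rangle$. Each $g\in\Gamma\setminus E$ is a product $g_{1}\cdots g_{k}$ whose factors lie alternately in $A'\setminus E$ and $B'\setminus E$. For the given $k$, choose such a product minimizing $\sum|g_{i}|$.

Let $t$ be the Gromov product of $g_{i}^{-1}o$ and $g_{i+1}o$ at $o$. The points at distance $t$ from $o$ on $[o,g_{i}^{-1}o]$ and $[o,g_{i+1}o]$ are within distance $1$ of each other. So the second point is within distance $r'$ of $eo$ for some $e\in E$. Then
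\[
 |g_{i}e|+|e^{-1}g_{i+1}|\leq|g_{i}|+|g_{i+1}|-2t+2r'+1,
\]
and minimality gives $t\leq r'+1$.

The broken geodesic through the points $g_{1}\cdots g_{i}o$ thus has sides longer than $L$, and its Gromov products at the corners are bounded independently of $L$. For large $L$, its Hausdorff distance from $[o,go]$ is therefore bounded independently of $L$ and $g$. Hence $\Gamma o$ is quasiconvex, and $\Gamma$ is convex cocompact.

Moreover $[o,go]$ passes boundedly near $g_{1}o\in Ao\cup Bo$, and $|g_{1}|>L$. So in the ball model all the points $go$ with $g\in\Gamma\setminus E$ are uniformly close to $\Lambda(A)\cup\Lambda(B)$ when $L$ is large. Since $Eo$ accumulates only on $\Lambda(A)$, we get $\Lambda(\Gamma)\subset U$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:shape}]
Let $K^{+},K^{-}$ be the continua, and let $J$ be a Jordan curve separating them.

Each $x\in J$ is a conical limit point of $G$. So there are $g_{n}\in G$ and points $a\neq b$ such that $g_{n}^{-1}x\to a$, and $g_{n}\to x$ locally uniformly on $\Sinf\setminus\{b\}$. By Theorem \ref{thm:KM}, a quasi-Fuchsian limit set bounds a Jordan domain $\Delta$ with $a\in\Delta$ and $b\notin\overline{\Delta}$. For large $n$, the domain $g_{n}\Delta$ contains $x$ and is arbitrarily small.

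We can therefore cover $J$ by finitely many small Jordan domains $\Delta_{1},\ldots,\Delta_{m}$ that meet $J$, have closures disjoint from $K^{\pm}$, and are bounded by quasi-Fuchsian limit sets $\Lambda_{1},\ldots,\Lambda_{m}$. We may assume that none of them contains another. Then two of the domains can meet only if their boundaries meet, so $\bigcup\Lambda_{i}$ is connected. It separates $K^{+}$ from $K^{-}$, because a path joining them meets $J$ and so enters some $\Delta_{i}$. Number the curves so that each one meets the union of the preceding ones.

Apply Lemma \ref{lem:combine} $m-1$ times. This gives a convex cocompact group $\widehat\Gamma$ whose limit set contains $\bigcup\Lambda_{i}$ and misses $K^{+}\cup K^{-}$. The limit set stays connected at each step. Indeed, $X=\Lambda(A)\cup\Lambda(B)$ is connected and meets its image under each element of $A'\cup B'$. So the orbit of $X$ is connected, and it is dense in the new limit set.

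Let $\Omega^{+}$ be the component of $\Omega(\widehat\Gamma)$ containing $K^{+}$. It is simply connected, and its closure misses $K^{-}$. Its stabilizer $\Gamma$ acts on it cocompactly, so $\Gamma$ is a closed surface group with limit set $\partial\Omega^{+}$. By a theorem of Thurston, a finitely generated subgroup of a convex cocompact group of infinite covolume is convex cocompact. Hence $\Gamma$ is quasi-Fuchsian, and the Jordan curve $\partial\Omega^{+}$ separates $K^{+}$ from $K^{-}$.
\end{proof}

We shall also need a standard case of Klein's combination theorem.

\begin{lemma}\label{lem:klein}
Let $\Gamma\subset G$ be convex cocompact, and let $O_{1},O_{2}$ be nonempty open subsets of $\Omega(\Gamma)$. There is $g\in G$ such that $\langle\Gamma,g\rangle\cong\Gamma*\Z$ is convex cocompact with nonempty domain of discontinuity. Its quotient manifold is obtained from $\H^{3}/\Gamma$ by removing two arbitrarily small half-spaces, based in $O_{1}$ and $O_{2}$, and gluing their boundary planes.
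\end{lemma}

\begin{proof}
Choose small round disks in $O_{1}$ and $O_{2}$ all of whose $\Gamma$-translates are disjoint. The pairs of fixed points of elements of $G$ are dense in $\Sinf\times\Sinf$. So a high power of some element maps the exterior of the first disk into the interior of the second. Let $g$ be this power, and apply Klein's theorem.
\end{proof}

\section{Linked catenoids in $\H^{3}$}\label{sec:linked}

We use the upper half space model, with $\Sinf=\C\cup\{\infty\}$. For small $\epsilon>0$, let $D_{1}$ and $D_{2}$ be the closed disks of radius $1-\epsilon$ centered at $i$ and $-i$. Let $\iota(z)=10i/z$, and put
\[
 K^{+}=D_{1}\cup D_{2}\cup\{iy:|y|\geq1\}\cup\{\infty\},\qquad
 K^{-}=\iota(K^{+}).
\]
The set $K^{-}$ consists of the real segment $[-10,10]$ and two compact disks in $\{|\operatorname{Re}z|>5\}$. So $K^{+}$ and $K^{-}$ are disjoint continua.

The planes bounded by $\partial D_{1}$ and $\partial D_{2}$ have a common perpendicular geodesic $a^{+}$. Its endpoints are $\pm iy_{0}\in D_{1}\cup D_{2}$, where $y_{0}^{2}=1-(1-\epsilon)^{2}$. Put $a^{-}=\iota(a^{+})$, and consider the loops
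\[
 \ell^{+}=a^{+}\cup\{iy:|y|\geq y_{0}\}\cup\{\infty\},\qquad
 \ell^{-}=\iota(\ell^{+})
\]
in the closed ball $\H^{3}\cup\Sinf$. We have $\ell^{\pm}\subset a^{\pm}\cup K^{\pm}$. The loop $\ell^{-}$ bounds the vertical half-disk of radius $10/y_{0}$ over the real axis. The loop $\ell^{+}$ crosses this half-disk exactly once, at height $y_{0}$. Thus the two loops have linking number $\pm1$.

By Theorem \ref{thm:shape}, there is a quasi-Fuchsian group $\Gamma\subset G$ such that the two components $\Omega^{\pm}$ of $\Omega(\Gamma)$ contain $K^{\pm}$. Put $Q=\H^{3}/\Gamma$. Every closed connected embedded incompressible surface $\Sigma\subset Q$ is isotopic to a level surface of $S\times\R$. Its lift $\widetilde\Sigma$ divides $\H^{3}\cup\Omega(\Gamma)$ into two simply connected parts. We call the part containing $\Omega^{\pm}$ the \emph{$\pm$ side}. The same applies in any finite cover of $Q$.

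Linking has been used to force topology on area minimizers since \cite{And}. The form we need is the following.

\begin{lemma}\label{lem:link}
Let $\Sigma$ be a closed connected embedded incompressible surface in a finite cover of $Q$, and let $\gamma\in\Gamma$. It is impossible that $\gamma a^{+}$ lies on the $+$ side of $\widetilde\Sigma$ and $\gamma a^{-}$ lies on the $-$ side.
\end{lemma}

\begin{proof}
Otherwise $\gamma\ell^{+}$ and $\gamma\ell^{-}$ would lie in disjoint simply connected sets, and their linking number would be zero.
\end{proof}

The distance between the two planes tends to zero with $\epsilon$. We now fix $\epsilon$, depending on $M$, so small that the following two conditions hold.
\begin{itemize}
\item[(a)] Let $H_{1},H_{2}$ be the half-spaces over $D_{1},D_{2}$, and let $r_{0}$ be half the injectivity radius of $M$. For each $x\in a^{+}\setminus(H_{1}\cup H_{2})$,
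\[
 \Area\big(\partial B(x,r_{0})\setminus(H_{1}\cup H_{2})\big)<\pi r_{0}^{2}.
\]
\item[(b)] The circles $\partial D_{1}$ and $\partial D_{2}$ bound a catenoid, that is, an embedded minimal annulus of revolution about $a^{+}$. Such an annulus exists whenever the planes are close enough \cite{Gomes}.
\end{itemize}

\begin{lemma}\label{lem:notmin}
No closed connected embedded incompressible surface in $Q$ has least area in its integral homology class.
\end{lemma}

\begin{proof}
Suppose $\Sigma$ is such a surface. It is minimal, so it lies in the convex core. Hence $H_{1}$ and $H_{2}$ lie on the $+$ side of $\widetilde\Sigma$.

Suppose that $\widetilde\Sigma$ meets $a^{+}$ at a point $x$. The ball $B=B(x,r_{0})$ embeds in $Q$, and $\Area(\widetilde\Sigma\cap B)\geq\pi r_{0}^{2}$ by the monotonicity formula. Adding $B$ to the $+$ side replaces $\widetilde\Sigma\cap B$ by a subset of $\partial B\setminus(H_{1}\cup H_{2})$. By (a), this gives a homologous cycle of smaller area, which is impossible.

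So $a^{+}$ lies on the $+$ side. The same argument shows that $a^{-}$ lies on the $-$ side. This contradicts Lemma \ref{lem:link}.
\end{proof}

Catenoids were used as barriers in \cite{HW15}, and we use them in the same way.

\begin{proof}[\bf Proof of Theorem \ref{thm:many}]
Let $U^{+}$ be the closed region that is bounded by the catenoid in (b) and contains $a^{+}$. Put $U^{-}=\iota(U^{+})$. The closure of $U^{\pm}$ is a compact subset of $\H^{3}\cup\Omega^{\pm}$.

Choose a large, smooth, strictly convex compact core $N\cong S\times[-1,1]$ of $Q$, with $S\times\{\pm1\}$ facing $\Omega^{\pm}$. We can arrange that $\partial\widetilde N$ is transverse to $\partial U^{\pm}$, and that $U^{\pm}$ misses $\widetilde S\times\{\mp1\}$. The sets $V^{\pm}=U^{\pm}\cap\widetilde N$ are compact, so they lie in the interior of $B\times\R$ for some closed disk $B\subset\widetilde S$. By residual finiteness, $B$ embeds in a finite cover $S_{0}$ of $S$.

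Let $S'$ be a connected $n$-fold cover of $S_{0}$, and let $N'=S'\times[-1,1]$ be the corresponding cover of $N$. The genus of $S'$ is at most $Cn$, with $C$ independent of $n$. The surface $S'$ contains $n$ disjoint copies $B_{j}$ of $B$, which are the images of $\gamma_{j}B$ for some $\gamma_{j}\in\Gamma$. Let $V_{j}^{\pm}\subset N'$ be the image of $\gamma_{j}V^{\pm}$.

For $s\in\{+,-\}^{n}$, let $W_{s}$ be the closure of $N'\setminus\bigcup_{j}V_{j}^{s_{j}}$. Choose a function $S'\to(-1,1)$ that is close to $-1$ on $B_{j}$ when $s_{j}=+$, and close to $1$ on $B_{j}$ when $s_{j}=-$. Its graph $F_{s}$ is an incompressible surface in the interior of $W_{s}$.

The manifold $W_{s}$ is irreducible, since every component of every $V_{j}^{\pm}$ meets $\partial N'$. Its boundary consists of strictly convex faces and minimal faces, which meet at angles less than $\pi$. By \cite{MSY,HS}, the isotopy class of $F_{s}$ in $W_{s}$ contains a surface $\Sigma_{s}$ of least area. (The alternative of a one-sided limit does not occur in $S'\times\R$.) By the maximum principle $\Sigma_{s}$ misses $\partial W_{s}$, so it is an embedded stable minimal surface.

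The set $\gamma_{j}U^{s_{j}}$ is connected, misses $\widetilde\Sigma_{s}$, and reaches $\Omega^{s_{j}}$. So $\gamma_{j}a^{s_{j}}$ lies on the $s_{j}$ side of $\widetilde\Sigma_{s}$. By Lemma \ref{lem:link}, the $2^{n}$ surfaces $\Sigma_{s}$ are distinct. They are all isotopic in $N'$, and $N'$ embeds in a finite cover of $M$ by Theorem \ref{thm:Agol}(1).
\end{proof}

\section{The area norm}\label{sec:norm}

Let $M'$ be a finite cover of $M$. We write $[T]\in H^{1}(M';\R)$ for the class Poincar\'e dual to a closed oriented surface $T$, and we call $T$ \emph{minimizing} if $\Area(T)=\|[T]\|$. We use the following standard facts; see \cite{Federer} and \cite{BD}.
\begin{itemize}
\item If $\theta$ represents $\xi$, then $\|\xi\|$ is the supremum of $\int\theta\wedge\omega$ over all smooth closed $2$-forms $\omega$ with $|\omega|\leq1$.
\item For an integral class $\xi$, the least area of a dual integral cycle is $\|\xi\|$. It is attained by a smooth embedded minimal surface with integer multiplicities.
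\end{itemize}
By the triangle inequality, each component of such a cycle is minimizing. Pulling back to a cover of degree $d$ multiplies $\|\cdot\|$ by $d$, as one sees by averaging forms. So in a finite cover, any union of components of the preimage of a minimizing surface is minimizing.

\begin{lemma}\label{lem:T}
Some finite cover $M_{0}$ of $M$ contains a closed connected embedded minimizing surface $T$ such that
\begin{enumerate}
\item the map $\pi_{1}(T)\to\pi_{1}(M_{0})$ is not injective, and
\item its image lies in a convex cocompact subgroup with nonempty domain of discontinuity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=\H^{3}/\Gamma$ be as in section \ref{sec:linked}, and let $\Sigma\subset Q$ be a level surface. Apply Lemma \ref{lem:klein} with $O_{1}=\Omega^{+}$ and $O_{2}=\Omega^{-}$, using half-spaces that miss $\Sigma$. We obtain a group $\Gamma'\cong\Gamma*\Z$. The manifold $Q'=\H^{3}/\Gamma'$ contains $\Sigma$, together with a loop $\sigma$ that crosses $\Sigma$ exactly once.

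All covers of $M$ have injectivity radius at least $2r_{0}$. By the monotonicity formula, there is $R$ such that any closed connected minimal surface of area at most $\Area(\Sigma)$, in any cover of $M$, has diameter less than $R$. By Theorem \ref{thm:Agol}(1), the closed $R$-neighborhood of $\Sigma\cup\sigma$ in $Q'$ embeds in a finite cover $M_{0}$ of $M$.

Take a cycle of least area homologous to $\Sigma$ in $M_{0}$. Its intersection number with $\sigma$ is $\pm1$, so one of its components $T$ meets $\sigma$. Since $\Area(T)\leq\Area(\Sigma)$, the surface $T$ lies in the $R$-neighborhood of $\sigma$. Hence it lifts to $Q'$, which proves (2).

Suppose that $T$ is $\pi_{1}$-injective. Its genus is at least two, by the Gauss equation. By the Kurosh subgroup theorem, $\pi_{1}(T)\subset\Gamma*\Z$ is conjugate into $\Gamma$. So $T$ lifts to an embedded incompressible surface in $Q$. This lift has least area in its homology class, because a smaller cycle in $Q$ would project to a smaller cycle homologous to $T$ in $M_{0}$. That contradicts Lemma \ref{lem:notmin}.
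\end{proof}

We fix $M_{0}$ and $T$ for the rest of the paper. The next lemma says that the norm is almost additive when a suitable lift of $T$ is added to a given class.

\begin{lemma}\label{lem:add}
Let $\alpha\in\Vcal(M)$, and let $\rho,\delta>0$. There are a finite cover $M'$ of $M_{0}$, a component $T'\subset M'$ of the preimage of $T$, and a positive multiple $\beta$ of $[T']$ such that
\[
 |\beta|=\rho\qquad\text{and}\qquad|\alpha+\beta|\geq|\alpha|+\rho-\delta .
\]
\end{lemma}

\begin{proof}
Let $M_{1}$ be a finite cover of $M_{0}$ on which $\alpha$ is defined, and let $T_{1}\subset M_{1}$ be a component of the preimage of $T$. By Lemma \ref{lem:T}(2), the image of $\pi_{1}(T_{1})$ lies in a convex cocompact subgroup $\Gamma_{1}\subset\pi_{1}(M_{1})$ with $\Omega(\Gamma_{1})\neq\emptyset$. Applying Lemma \ref{lem:klein} twice in $\pi_{1}(M_{1})$ gives a convex cocompact subgroup $\Gamma_{1}*F_{2}$, where $F_{2}$ is free of rank two. By Theorem \ref{thm:Agol}(2), it is a retract of a finite index subgroup of $\pi_{1}(M_{1})$. After replacing $M_{1}$ by this cover, we may assume that there is a surjection
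\[
 \pi_{1}(M_{1})\longrightarrow F_{2}
\]
whose kernel contains the image of $\pi_{1}(T_{1})$.

The group $F_{2}$ has finite quotients, of orders $d_{j}\to\infty$, whose Cayley graphs form a family of expanders \cite{Lub}. Let $p_{j}:M'_{j}\to M_{1}$ be the corresponding covers. By \cite{Brooks}, their Cheeger constants are bounded below by some $h>0$. So every smooth function $u$ on $M'_{j}$, with median $m(u)$, satisfies
\begin{equation}\label{eq:cheeger}
 \int|u-m(u)|\leq\frac1h\int|du| .
\end{equation}
The surface $T_{1}$ lifts homeomorphically to a minimizing surface $T'_{j}\subset M'_{j}$. Put $A=\Area(T_{1})$, $t=\rho\Vol(M_{1})/A$, and $\beta_{j}=t\,d_{j}[T'_{j}]$. Then $|\beta_{j}|=\rho$. It suffices to prove that
\begin{equation}\label{eq:liminf}
 \liminf_{j\to\infty}\frac{\|p_{j}^{*}\alpha+\beta_{j}\|}{d_{j}}\geq\|\alpha\|+tA,
\end{equation}
where $\|\alpha\|$ is computed on $M_{1}$.

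On $M_{1}$, fix a closed $1$-form $\theta_{0}$ in the class $\alpha$, and a closed $1$-form $\theta_{1}$ in the class $[T_{1}]$ supported in a thin collar of $T_{1}$. Let $\theta_{1}'$ be the lift of $\theta_{1}$ to the collar of $T'_{j}$, extended by zero. Given $\eta>0$, choose closed $2$-forms $\omega_{0},\omega_{1}$ on $M_{1}$ with $|\omega_{0}|,|\omega_{1}|\leq1$ and
\[
 \int\theta_{0}\wedge\omega_{0}\geq\|\alpha\|-\eta,\qquad
 \int\theta_{1}\wedge\omega_{1}\geq A-\eta .
\]
For large $R$, choose a smooth function $\chi:M'_{j}\to[0,1]$ that equals $1$ on the collar of $T'_{j}$, vanishes outside the $R$-neighborhood of $T'_{j}$, and has $|d\chi|\leq2/R$. The volume of this neighborhood is at most a number $v(R)$ that does not depend on $j$. The form
\[
 \omega=\chi\,p_{j}^{*}\omega_{1}+(1-\chi)\,p_{j}^{*}\omega_{0}
\]
satisfies $|\omega|\leq1$ and $|d\omega|\leq4/R$.

Any closed form in the class $p_{j}^{*}\alpha+\beta_{j}$ can be written as
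\[
 \theta=p_{j}^{*}\theta_{0}+t\,d_{j}\theta_{1}'+du .
\]
We pair its three terms with $\omega$. For the first two,
\begin{align*}
 \int p_{j}^{*}\theta_{0}\wedge\omega&\geq d_{j}(\|\alpha\|-\eta)-2v(R)\sup|\theta_{0}|,\\
 \int t\,d_{j}\theta_{1}'\wedge\omega&\geq t\,d_{j}(A-\eta).
\end{align*}
For the third, put $C_{0}=\int_{M_{1}}(|\theta_{0}|+t|\theta_{1}|)$. By Stokes' theorem and \eqref{eq:cheeger},
\[
 \Big|\int du\wedge\omega\Big|=\Big|\int(u-m(u))\,d\omega\Big|
 \leq\frac{4}{hR}\int|du|\leq\frac{4}{hR}\Big(\int|\theta|+C_{0}d_{j}\Big).
\]
Since $\int|\theta|\geq\int\theta\wedge\omega$, we conclude that
\[
 \Big(1+\frac4{hR}\Big)\frac1{d_{j}}\int|\theta|\geq
 \|\alpha\|+tA-(1+t)\eta-\frac{4C_{0}}{hR}-\frac{2v(R)\sup|\theta_{0}|}{d_{j}} .
\]
Take the infimum over $\theta$. Then let $j\to\infty$, $R\to\infty$ and $\eta\to0$, in this order. This proves \eqref{eq:liminf}.
\end{proof}

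\section{Minimal foliations}\label{sec:fol}

By a \emph{minimal foliation} of a finite cover $M'$ of $M$ we mean a co-oriented $C^{2}$ foliation $\Fcal$ whose leaves are minimal surfaces. The leaves need not be compact. Let $\nu$ be its unit normal field, and let $\omega_{\Fcal}$ be the contraction of the volume form with $\nu$. Since $\operatorname{div}\nu=0$, the form $\omega_{\Fcal}$ is closed, and $|\omega_{\Fcal}|=1$. For a class $\xi=[\theta]\in H^{1}(M';\R)$ put
\[
 \Fcal(\xi)=\frac1{\Vol(M')}\int_{M'}\theta\wedge\omega_{\Fcal}.
\]
This number does not change when $\Fcal$ and $\xi$ are lifted to a further cover. So $\Fcal$ defines a linear function on $\Vcal(M)$, and
\begin{equation}\label{eq:calib}
 \Fcal(\xi)\leq|\xi|\qquad\text{for all }\xi\in\Vcal(M).
\end{equation}

\begin{definition}\label{def:minimal}
A class $\xi\in\Vcal(M)$ is \emph{minimal} if $\Fcal(\xi)=|\xi|$ for some minimal foliation $\Fcal$ of some finite cover of $M$.
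\end{definition}

If $\Fcal$ is a minimal fibration of $M'$ with fiber $F$, then
\[
 \Fcal([F])=\Area(F)/\Vol(M')\geq|[F]| .
\]
So every positive multiple of $[F]$ is minimal.

The following properties are well known; compare \cite{Solomon}.

\begin{lemma}\label{lem:basic}
Let $\widetilde\Fcal$ be the lift to $\H^{3}$ of a minimal foliation of a closed hyperbolic $3$-manifold. Each leaf of $\widetilde\Fcal$ is a plane that meets each transversal at most once, and $|\nabla\nu|\leq L_{0}$ for a universal constant $L_{0}$.
\end{lemma}

\begin{proof}
By the Gauss equation there is no minimal torus, so the foliation has no Reeb component. The first statement follows from Novikov's theorem \cite{Nov}.

A leaf of $\widetilde\Fcal$ is simply connected, so the normal variation through nearby leaves defines a positive Jacobi field $f$ on it. The leaf is therefore stable, and its second fundamental form is universally bounded \cite{Schoen}. This bounds the derivatives of $\nu$ along the leaf. In the normal direction, $\nabla_{\nu}\nu$ is the leafwise gradient of $-\log f$. It is bounded by the Harnack inequality and the interior gradient estimate for the Jacobi equation.
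\end{proof}

We now show that a minimal foliation misses being tangent to $T$ by a definite amount. The bound is uniform over all covers and all foliations.

\begin{lemma}\label{lem:defect}
There is $c_{1}\in(0,1)$ with the following property. Let $M'$ be a finite cover of $M_{0}$, let $T'\subset M'$ be a union of components of the preimage of $T$, and let $\Fcal$ be a minimal foliation of $M'$. Then
\[
 \int_{T'}\omega_{\Fcal}\leq(1-c_{1})\Area(T').
\]
\end{lemma}

\begin{proof}
Let $\widetilde T\subset\H^{3}$ be a component of the preimage of $T$, with unit normal $n$. It is properly embedded, and by Lemma \ref{lem:T}(1) it contains an essential simple closed curve $\sigma$. Let $B$ be a closed ball containing the $1$-neighborhood of $\sigma$. Choose a compact connected subsurface $P\subset\widetilde T$ that contains $\sigma$ and has $\dist(\partial P,B)>1$.

\begin{claim}
There is $\delta>0$ such that $\max_{P}|\nu-n|\geq\delta$ for every foliation $\widetilde\Fcal$ as in Lemma \ref{lem:basic}.
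\end{claim}

Suppose that $|\nu-n|<\delta$ on $P$. Use normal coordinates $(y,z)\in P\times[-z_{0},z_{0}]$, where $z_{0}<1$ is small and depends only on $P$ and $L_{0}$. By Lemma \ref{lem:basic},
\[
 |\nu-\partial_{z}|\leq\delta+L_{0}|z| .
\]
If $\delta$ is small, the vertical segments are therefore transversals. Moreover the leaves are locally graphs $z=z(y)$ with $|\nabla z|\leq C(\delta+|z|)$.

Let $L$ be the leaf through a fixed point $y_{1}\in P$. Join $y_{1}$ to any other point of $P$ by a path in $P$ of bounded length. By Gronwall's inequality, the path lifts to $L$ with $|z|\leq C'\delta$, where $C'$ depends only on $P$ and $L_{0}$. Take $\delta$ so small that $C'\delta<z_{0}$. Then $L$ meets every vertical segment, and by Lemma \ref{lem:basic} it meets each one only once. So $L$ contains a graph $P'$ over $P$.

The curve $\sigma'\subset P'$ over $\sigma$ bounds a disk $\Delta$ in the plane $L$. This disk is minimal and its boundary lies in $B$, so $\Delta\subset B$ by the convex hull property. Thus $\Delta$ misses $\partial P'$, and being connected it lies in $P'$. Hence $\sigma$ is contractible in $P$. This contradiction proves the Claim.

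The field $\nu-n$ is uniformly Lipschitz along $P$. So the Claim gives a constant $c_{0}>0$ such that, for every $\widetilde\Fcal$,
\begin{equation}\label{eq:local}
 \int_{P}(1-\langle\nu,n\rangle)=\frac12\int_{P}|\nu-n|^{2}\geq c_{0}.
\end{equation}

Let $m$ be the degree of $T'\to T$, and let $k$ be the maximal number of preimages of a point under $P\to T$. The covering $\H^{3}\to M_{0}$ has exactly $m$ lifts $\H^{3}\to M'$ that map $\widetilde T$ into $T'$. Pull $\Fcal$ back by each of them and apply \eqref{eq:local}. The $m$ images of $P$ together cover each point of $T'$ at most $k$ times, so
\[
 \Area(T')-\int_{T'}\omega_{\Fcal}=\int_{T'}(1-\langle\nu,n\rangle)
 \geq\frac{mc_{0}}k=\frac{c_{0}}{k\Area(T)}\Area(T').
\]
This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Let $c_{1}$ be the constant of Lemma \ref{lem:defect}, and put $c=c_{1}/8$. Consider the ball of radius $r$ about a class $\alpha\in\Vcal(M)$. By Lemma \ref{lem:add}, there is a positive multiple $\beta$ of the class of a component $T'$ of the preimage of $T$, in some finite cover, such that
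\begin{equation}\label{eq:beta}
 |\beta|=\frac r2,\qquad|\alpha+\beta|\geq|\alpha|+\frac r2-\frac{c_{1}r}8 .
\end{equation}
The ball of radius $cr$ about $\alpha+\beta$ lies in the given ball. We show that it contains no minimal class.

Let $\xi$ be a minimal class, with $\Fcal(\xi)=|\xi|$, and put $s=|\xi-\alpha-\beta|$. Pass to a finite cover on which $\alpha$, $\beta$, $\xi$ and $\Fcal$ are all defined. The preimage of $T'$ in this cover is minimizing, so Lemma \ref{lem:defect} gives
\[
 \Fcal(\beta)\leq(1-c_{1})|\beta| .
\]
Together with \eqref{eq:calib}, this yields
\[
 |\xi|=\Fcal(\alpha)+\Fcal(\beta)+\Fcal(\xi-\alpha-\beta)
 \leq|\alpha|+(1-c_{1})\frac r2+s .
\]
On the other hand, by \eqref{eq:beta},
\[
 |\xi|\geq|\alpha+\beta|-s\geq|\alpha|+\frac r2-\frac{c_{1}r}8-s .
\]
Therefore $s\geq3c_{1}r/16>cr$. This proves the first assertion.

It follows that the complement of the closure of the set of minimal classes is open and dense in $\Vcal(M)$. The fibered classes are dense by Theorem \ref{thm:Agol}(3). So those that lie in this complement form an open and dense subset of the set of fibered classes. Isotopic fibrations have the same class, and the second assertion follows.
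\end{proof}

\begin{corollary}
Every closed hyperbolic $3$-manifold has a finite cover with infinitely many pairwise non-isotopic fibrations over the circle, none of which is isotopic to a minimal fibration.
\end{corollary}

\begin{proof}
Take an open ball in $\Vcal(M)$ with no minimal class. It contains a fibered class, defined on a finite cover $M'$. The proof of Lemma \ref{lem:add} shows that $\pi_{1}(M')$ has a finite index subgroup that surjects onto $F_{2}$, so we may assume $b_{1}(M')\geq2$. The classes represented by nowhere vanishing closed $1$-forms make up an open subset of $H^{1}(M';\R)$, and the rational ones are fibered. Hence the ball meets infinitely many fibered rays of $H^{1}(M';\R)$. None of these rays is minimal.
\end{proof}

\end{document}
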